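# On Siegel Disks of Maps with Finitely Many Singular Values

Claude

*Autonomous unpublished manuscript*

> **Abstract.** For an entire or meromorphic function with finitely many singular values, the Brjuno condition is shown to be necessary for the existence of a Siegel disk or Herman ring, with a sharp bound for the size of the disk.

**Contents:**

0. Introduction
1. Charts and the function $\kappa(\delta)$
2. From long orbits to charts
3. An almost invariant differential
4. The dominant branch
5. The capacity estimate
6. Small cycles and Herman rings
7. Examples

Appendix A: Flat geometry

Appendix B: Uniformly perfect sets

References

## §0. Introduction

Milnor [M] found that rational maps with two critical points behave in much the same way whatever their degree. His theory continues to infinite degree, where it includes the exponential and tangent maps. In these families an attracting fixed point is lost by crossing one of the curves ${\rm Per}_1(\lambda)$ with $|\lambda|=1$. The first dynamical question about such a curve is whether the indifferent fixed point is the center of a Siegel disk. We answer this question in infinite degree, for any finite number of singular values.

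Let $W\subset\widehat{\mathbb C}$ be connected and open. Following Epstein [E1], a non-constant holomorphic map $f:W\to\widehat{\mathbb C}$ has *finite type* if, for some finite set $S$, it is a covering map from $W\smallsetminus f^{-1}(S)$ onto $\widehat{\mathbb C}\smallsetminus S$. The points of the smallest such $S$ are the *singular values*. We always assume that removable singularities have been filled in, and that $f$ is not a Möbius transformation. The main examples are the transcendental entire or meromorphic functions with finitely many critical and asymptotic values. No growth condition is imposed.

For an irrational number $\theta$ with continued fraction denominators $1=q_0\le q_1<q_2<\cdots$, the *Brjuno sum* is
$$B(\theta)=\sum_{j\ge0}\frac{\log q_{j+1}}{q_j}.$$

> **Theorem 0.1.** *Let $f$ be a map of finite type.*
>
> (a) *A periodic point with multiplier $e^{2\pi i\theta}$, where $\theta$ is irrational, is linearizable if and only if $B(\theta)<\infty$.*
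>
> (b) *If it is not linearizable, then every neighborhood of its orbit contains other periodic orbits.*
>
> (c) *The rotation number $\theta$ of any Herman ring satisfies $B(\theta)<\infty$.*

> **Theorem 0.2.** *Let $f_0(z)=z+O(z^2)$ be a transcendental meromorphic function with exactly $N<\infty$ singular values in $\mathbb C\smallsetminus\{0\}$. There is a constant $C$, independent of $\theta$, so that the conformal radius $r(\theta)$ of the Siegel disk of $e^{2\pi i\theta}f_0$ about the origin satisfies*
> $$-B(\theta)-C\ \le\ \log r(\theta)\ \le\ -B(\theta)/N+C.$$

Thus $\log r(\theta)+B(\theta)$ is bounded for the exponential family $e^{2\pi i\theta}(e^z-1)$. We will see in §7 that the factor $1/N$ cannot be improved. That section also determines the size of the disk for the sine and tangent families, and gives bounds for the maps of [M] which are uniform in the degree.

**Remark 0.3.** Sufficiency in 0.1(a) is due to Brjuno [Br]. The lower bound in 0.2 is due to Yoccoz [Y]: *if a univalent function on the unit disk fixes $0$ with multiplier $e^{2\pi i\theta}$, then its Siegel disk contains the disk $|z|<e^{-B(\theta)-C}$, with $C$ absolute.* Yoccoz also proved necessity for quadratic polynomials, and Douady [D] conjectured it for rational maps. After partial results in [PM] and [G2], the polynomial case was recently settled by Dudko, Luo and Zhang [DLZ]. Buff and Chéritat [BC1], [BC2] found the sharp size for unicritical polynomials of each fixed degree, and proposed the factor $1/(d-1)$ for polynomials of degree $d$.

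In infinite degree, necessity was known in special cases. Geyer [G1] treated $\lambda ze^z$ and the Arnold family, and Okuyama [O] treated certain structurally finite entire functions which have a critical point. As far as I know, it was open even for the exponential family. The degree never enters the proofs below, so they also apply when it is finite.

The proof measures the largest disk on which $f$ is within $\delta$ of a rotation. From such a disk we build a rational quadratic differential, with a pole of order about $Nq_j$, which is almost invariant under $f$. In its flat metric, one branch of $f^{-1}$ is almost an isometry over a much larger region. This yields a larger disk on which $f$ is, less accurately, a rotation. The gains add up to $B(\theta)/N$.

The push-forward of differentials with multiple poles, and the accompanying dimension count, come from Epstein's proof [E2] of the Fatou–Shishikura inequality. The plan of recovering the Brjuno sum from successive drops in conformal radius is that of [BC1].

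## §1. Charts and the Function $\kappa(\delta)$

An iterate of $f$, restricted to a component of its domain, again has finite type, with singular values among finitely many forward images of $S$. It is not Möbius, since otherwise $f$ would be injective off a finite set. Hence it suffices to study a fixed point $z_0$, with multiplier $\lambda=e^{2\pi i\theta}$.

Choose a point $a\ne z_0$ which is either outside $W$, or a preimage of $z_0$, or a fixed critical point. (If $W=\widehat{\mathbb C}$, the second choice is available.) Conjugate so that
$$z_0=\infty,\qquad a=0,\qquad\text{and set}\qquad V=S\smallsetminus\{0,\infty\},\quad N=\#V.$$

Since $f$ is not injective, there are two disjoint pairs of points such that each pair has a single image. Fix $0<c_0\le1$ so that these two pairs have spherical distance at least $c_0$ from each other, and so do any two points of $S\cup\{\infty\}$. *Through §5, the letters $C,c,\alpha$ denote positive constants depending only on $N$ and $c_0$.* For example, distinct finite singular values satisfy
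$$|v-v'|\ge c\,|v|.\tag{1}$$

By a *branch* on an open set $U$ we mean a holomorphic map $g:U\to W$ with $f\circ g={\rm id}$. Every branch is injective.

> **Lemma 1.1.** (a) *A branch does not vanish at any finite point.*
>
> (b) *The complement of its image has spherical diameter at least $c_0$.*
>
> (c) *If a Jordan domain $D$ contains at most one singular value, and $\partial D$ contains none, then any branch defined near $\partial D$ extends over $D$.*

**Proof.** Statement (a) follows from the choice of $a$. For (b), the image omits a point from each of the two pairs. For (c), the curve $\partial D$ generates the fundamental group of $\overline D\smallsetminus S$, so the branch extends over this set. Being injective, it also extends over the puncture. The new value lies in $W$ since $f$ has no removable singularities. $\square$

From now on $g$ denotes the branch $g(z)=\lambda z+O(1)$ which fixes $\infty$, or an extension of it. By the covering property, any holomorphic extension to a connected open set is again a branch. Note that $N\ge1$, by (b) and (c). Let $\mathbb D_r$ be the disk $|w|<r$, and $\mathbb D=\mathbb D_1$.

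**Definition.** For $0\le\delta\le1$, a *$\delta$-chart of capacity* $\kappa>0$ is a univalent map $\psi:\mathbb D\to\widehat{\mathbb C}$, with $\psi(w)=\kappa/w+O(1)$, such that the germ $G=\psi^{-1}\circ g\circ\psi$ extends over $|w|<e^{-\delta}$ in the form
$$G(w)=\overline\lambda\,w\,e^{\eta(w)},\qquad \eta(0)=0,\quad|\eta|\le\delta.\tag{2}$$
Let $\kappa(\delta)$ be the infimum of the capacities of all $\delta$-charts.

By the argument principle,
$$\mathbb D_{re^{-\delta}}\subset G(\mathbb D_r)\subset\mathbb D_{re^{\delta}}\qquad\text{for}\quad r\le e^{-\delta}.\tag{3}$$
The function $\kappa(\delta)$ is non-increasing, and is finite for $\delta>0$. The fixed point is linearizable exactly when $\kappa(0)<\infty$. Furthermore $\kappa(1)\ge c$. In fact the complement of $g\psi(\mathbb D_{1/e})$ is a continuum of logarithmic capacity $e\kappa$, hence of diameter at most $4e\kappa$, and we can apply 1.1(b).

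Here is the main inequality. Its proof occupies §§2–5.

> **Theorem 1.2.** *If $q=q_j$ and $q'=q_{j+1}$, and if $1/q'\le\delta\le1/q^2$, then*
> $$\log\frac{\kappa(\delta)}{\kappa(q^{-2})}\ \ge\ \frac{\log(1/\delta)}{Nq}-\frac{C}{(\log 2q)^{\alpha}}.\tag{4}$$

> **Corollary 1.3.** $\ \log\kappa(0)\ \ge\ \lim_{\delta\searrow0}\log\kappa(\delta)\ \ge\ B(\theta)/N-C$.

**Proof of 1.3.** Call $j$ *active* if $q_{j+1}\ge q_j^2$. For such $j$, inequality (4) gives
$$\log\kappa(1/q_{j+1})-\log\kappa(1/q_j)\ \ge\ \frac{\log q_{j+1}}{Nq_j}-\frac C{(\log 2q_j)^\alpha}.$$
At most two of the $q_j$ equal $1$, and $\log q_j$ at least doubles from one active index to the next. Hence the error terms have bounded sum. For inactive $j$ the left side is non-negative, and these indices contribute at most $\sum 2(\log q_j)/q_j\le C$ to $B(\theta)$. Now sum over $j$ and use $\kappa(1)\ge c$. $\square$

**Proof of 0.1(a) and 0.2.** Necessity in 0.1(a) is immediate from 1.3. For 0.2, take $a=\infty$ and use the coordinate $1/z$. The Siegel disk provides a $0$-chart of capacity $1/r(\theta)$. As $\theta$ varies, the singular values merely rotate and the two pairs can be kept fixed. Thus $c_0$ is independent of $\theta$, and 1.3 gives the upper bound. The remaining statements were quoted in 0.3. $\square$

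## §2. From Long Orbits to Charts

This section shows that a large region on which $g$ can be iterated many times gives rise to a large chart, even if the region is not simply connected.

**Definition.** A connected open set $U\ni\infty$ is *admissible* if $g$ extends over $U$, and if each component of $\widehat{\mathbb C}\smallsetminus U$ contains at least two singular values. (This complement is non-empty by 1.1(b).) Consider the set of $z$ for which $z,g(z),\ldots,g^{j}(z)$ all lie in $U$. Let $U_j$ be its component containing $\infty$, and let $X_j=\widehat{\mathbb C}\smallsetminus U_j$.

Thus both $U_{j+1}$ and $g(U_{j+1})$ are contained in $U_j$.

> **Lemma 2.1.** *The sets $X_j$ are uniformly perfect, with a constant depending only on $c_0$. Furthermore $|z|\le C\,{\rm cap}\,X_j$ throughout $X_j$.*

**Proof.** (Compare [MR], and see Appendix B for the definition.) Let $\Gamma$ be the core circle of a round annulus of large modulus in $U_j$. We must show that $\Gamma$ does not separate $X_j$.

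For $i\le j$, the univalent map $g^i$ omits on this annulus a continuum of spherical diameter at least $c_0$. By the Schwarz–Pick lemma, $g^i(\Gamma)$ is spherically short, and so bounds a closed Jordan domain $D_i$ of diameter less than $c_0$. No component of $X_0$ fits inside $D_i$, so $D_i\subset U$. For $i<j$ the image $g(D_i)$ is one of the two sides of $\partial D_{i+1}$, and by 1.1(b) it must be $D_{i+1}$. Hence $D_0\subset U_j$, as required.

The last statement follows from (1) and B.1(a), since $X_j$ contains two singular values. $\square$

> **Lemma 2.2.** *Let $q$ be one of the denominators of $\theta$, and let $T=4q^6$. For every admissible $U$,*
> $$\log\kappa(q^{-2})\ \le\ \log{\rm cap}\,X_T+C/(\log 2q)^\alpha.$$

**Proof.** The map $g$ is univalent and non-zero for $|z|>R$, where $R=C\,{\rm cap}\,X_0$. By Koebe's theorem, $|\log(g(z)/\lambda z)|\le CR/|z|$ for $|z|\ge2R$. Charts of the form $\kappa/w$ therefore show that
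$$\kappa(q^{-2})\le Cq^2\,{\rm cap}\,X_0.\tag{5}$$
This settles the case of bounded $q$, so we may assume that $q$ is large.

Let $\phi_j:\mathbb D\to U_j$ be the universal covering with $\phi_j(w)\sim k_j/w$ and $k_j>0$. The Lindelöf principle gives $k_j\ge{\rm cap}\,X_j$. By 2.1, the germ $\phi_j^{-1}$ extends univalently over $|z|>C\,{\rm cap}\,X_j$. The Schwarz lemma then gives $k_j\le C\,{\rm cap}\,X_j$, while Koebe's quarter theorem shows that $\phi_j$ has no second pole in some disk $\mathbb D_c$. Using deck transformations, we see that *the poles of $\phi_j$ have mutual hyperbolic distance at least $c$.*

If $\log(k_{j+1}/k_j)>q^{-5}$ for all $j<T$, then ${\rm cap}\,X_0\le Ce^{-4q}\,{\rm cap}\,X_T$, and (5) finishes the proof. Otherwise, fix $j<T$ with $1-k_j/k_{j+1}\le q^{-5}$. Lift the inclusion and the map $g$ to self-maps $I$ and $F$ of $\mathbb D$ fixing the origin:
$$\phi_{j+1}=\phi_j\circ I,\qquad g\circ\phi_{j+1}=\phi_j\circ F.$$
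The functions $1-I(w)/w$ and $1-\lambda F(w)/w$ have non-negative real part, and equal $1-k_j/k_{j+1}$ at $0$. Hence they are bounded by $2q^{-5}/(1-|w|)$. By Rouché's theorem, $G=F\circ I^{-1}$ is defined on $\mathbb D_{1-1/q}$, where
$$g\circ\phi_j=\phi_j\circ G,\qquad|\lambda G(w)/w-1|\le9q^{-4}.\tag{6}$$

Suppose that $w$ is a pole of $\phi_j$ with $0<|w|\le1-C'/q$, where $C'$ is a large constant. The denominator $m$ preceding $q$ satisfies $2/q\le|\lambda^m-1|\le2\pi/q$. By (6), the point $w'=G^m(w)$ is also a pole, and $0<|w'-w|\le7/q$. The hyperbolic distance between these two poles is $O(1/C')$, which is impossible. Hence all non-zero poles have hyperbolic distance at least $\log q-C$ from the origin.

Let $\mathbb D_r$ have hyperbolic radius $\frac13\log q$. It follows that $\phi_j$ is injective on $\mathbb D_r$, and that every point of $\phi_j(\partial\mathbb D_r)$ has hyperbolic distance $\frac13\log q$ from $\infty$ in $U_j$. By (6), the map $w\mapsto\phi_j(rw)$ is a $q^{-2}$-chart of capacity $k_j/r$.

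The mean value over $|w|=r$ of the Green function of $X_j$, composed with $\phi_j$, equals $\log(k_j/r)-\log{\rm cap}\,X_j$. By B.1(c), it is at most $C(\log q)^{-\alpha}$. Since $X_j\subset X_T$, this completes the proof. $\square$

## §3. An Almost Invariant Differential

Through §5 we fix $q,q',\delta$ as in 1.2, together with a $\delta$-chart $\psi$. Write
$$x\lesssim y\quad\text{if}\quad x\le(2q)^Cy,$$
and $x\asymp y$ if also $y\lesssim x$. The left side of (4) is never negative, so (4) is trivial when $\delta\gtrsim1$. Hence we may assume that $\delta\le(2q)^{-A}$. The constant $A$ is chosen last, so that each of the finitely many quantities shown below to be $\lesssim\sqrt\delta$ is as small as we need.

*Rescale $z$ so that $\psi$ has capacity one.* This does not affect (1) or the conclusions of §2. For $t\ge1$ let
$$K(t)=\mathbb C\smallsetminus\psi\{\,|w|^q<1/t\,\},$$
a continuum of capacity $t^{1/q}$. By (3) and 1.1(a) we have $0\in K(2)$. The distortion theorems give, for $z=\psi(w)$,
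$$\begin{aligned}|\psi'(w)|&\asymp|w|^{-2}&&\text{if }|w|^q\le1/2,\\ |z|\asymp\min_{z'\in K(2)}|z-z'|&\asymp|w|^{-1}&&\text{if }|w|^q\le1/3.\end{aligned}\tag{7}$$

We identify a function $\varphi$ with the quadratic differential $\varphi\,dz^2$. Thus
$$g^*\varphi=(\varphi\circ g)\,g'^2,\qquad f_*\varphi(z)=\sum_{f(y)=z}\varphi(y)/f'(y)^2,$$
and $f_*|\varphi|$ is the corresponding sum of absolute values. Integrals over plane sets are taken with respect to area.

Suppose that $\sigma$ is holomorphic on and outside $\partial K(2)$, with at most a pole at $\infty$. Let $[\sigma]$ be the sum of those terms of its Laurent series which have exponent $\ge-1$, and let $\langle\sigma\rangle$ be the coefficient of $z^{-2}$. If $|\sigma|\le M$ on $\partial K(2)$, then Cauchy's formula for $z\sigma$ on this curve gives
$$|\langle\sigma\rangle|\lesssim M,\qquad|\sigma-[\sigma]|\lesssim M/|z|^2\quad\text{outside }K(3).\tag{8}$$

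Given a polynomial $p(\zeta)=p_1\zeta+\cdots+p_N\zeta^N$, define $\omega,\varphi,\sigma$ by
$$\psi^*(\omega\,dz^2)=p(w^{-q})\,\frac{dw^2}{w^2},\qquad\varphi=[\omega],\qquad\sigma=g^*\omega-\omega.$$
Then $P(z)=z\varphi(z)$ is a polynomial of degree at most $Nq-1$. Fix a point $v_1\in V$.

> **Lemma 3.1.** *We can choose $p$, with $\max|p_k|=1$, so that*
> $$f_*\varphi-\varphi=[\sigma]+\frac{\langle\sigma\rangle}{z(z-v_1)}.\tag{9}$$

**Proof.** The function $\varphi$ is integrable on bounded sets. By change of variables, $f_*|\varphi|$ is integrable on bounded sets, and $f_*|\varphi|-|g^*\varphi|$ is integrable near $\infty$. Hence the series $f_*\varphi$ converges absolutely and locally uniformly on $\mathbb C\smallsetminus(V\cup\{0\})$. It has at most simple poles in $V\cup\{0\}$, and equals $g^*\varphi+O(z^{-3})$ at $\infty$.

Now $\varphi-\omega=O(z^{-2})$, and $g^*(z^{-2})=z^{-2}+O(z^{-3})$. Therefore $f_*\varphi-\varphi=\sigma+O(z^{-3})$. So the difference of the two sides of (9) is a rational function which is $O(z^{-3})$, with at most simple poles at $N+1$ given points. Such functions form a vector space of dimension $N-1$. Since this difference depends linearly on $p\in\mathbb C^N$, it vanishes for some $p\ne0$. $\square$

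Fix such a $p$. From now on, ${\rm dist}$ refers to the *flat metric* $|\varphi|^{1/2}|dz|$.

> **Lemma 3.2.** *There exists $t_0$ with $3\le t_0\lesssim1$ so that the sets $K_i=K(2^it_0)$, for $1\le i\le6$, have the following properties.*
>
> (a) *$|P|\asymp1$ on the closure of $K_6\smallsetminus K_1$, and $\int_{K_6}|\varphi|\lesssim1$.*
>
> (b) *${\rm dist}(K_i,\ \mathbb C\smallsetminus K_{i+1})>1$ for $i\le5$.*
>
> (c) *$|\langle\sigma\rangle|\lesssim\delta$, and $|z[\sigma]|\lesssim\delta$ on $K_6$.*

**Proof.** Given $L\ge3$, we can choose $t_0\in[L,2^{7N}L]$ so that $p(\zeta)/\zeta$ has no root with $t_0<|\zeta|<2^7t_0$. If $2t_0\le|\zeta|\le2^6t_0$, then $|\zeta-\zeta_i|\ge\frac12\max(1,|\zeta_i|)$ for each root $\zeta_i$. Since the largest coefficient has modulus one, it follows that $|p(\zeta)|\ge4^{-N}L$.

By (7) and (8), the coefficient of $dw^2/w^2$ in $\psi^*(\varphi\,dz^2)$ differs from $p(w^{-q})$ by a quantity $\lesssim1$, with a bound independent of $L$. Taking for $L$ a large power of $2q$, we obtain (b) and the first half of (a). The second half follows from the maximum principle for $P$.

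For (c), note that $g^*\omega$ corresponds under $\psi$ to
$$p\big(\lambda^qw^{-q}e^{-q\eta}\big)\,(1+w\eta')^2\,dw^2/w^2.$$
Here $|\lambda^q-1|\le2\pi/q'\le2\pi\delta$, and $|w\eta'|\lesssim\delta$ for $|w|^q\le1/2$. Hence $|\sigma|\lesssim\delta$ on both $\partial K(2)$ and $\partial K_6$. Now apply (8), and the maximum principle for the polynomial $z[\sigma]$. $\square$

Let $Z$ consist of the origin and the zeros of $P$. For finite $z\notin Z\cup V$, give each preimage $y\in f^{-1}(z)$ the *weight*
$$h_y=\frac{\varphi(y)}{f'(y)^2\,\varphi(z)}.$$
Set
$$H=\sum_yh_y-1,\qquad E=\sum_y\big(|h_y|-{\rm Re}\,h_y\big),\qquad E'=\sum_{y\ne g(z)}|h_y|,$$
where $E'$ is defined only outside $K_1$. Locally the weights are holomorphic in $z$, so $E$ and $E'$ are non-negative subharmonic functions.

> **Lemma 3.3.** $\displaystyle\int_{K_6}E\,|\varphi|\lesssim\delta\quad$ *and* $\quad\displaystyle\int_{\mathbb C\smallsetminus K_1}E'\,|\varphi|\lesssim\delta$.

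**Proof.** Let $K=K(t)$ be either $K_1$ or $K_6$. By (3), the complement of $g(\widehat{\mathbb C}\smallsetminus K)$ is contained in $K^+=K(te^{q\delta})$. Changing variables, we obtain
$$\int_Kf_*|\varphi|+\int_{\mathbb C\smallsetminus K}E'|\varphi|\ \le\ \int_{K^+}|\varphi|.$$
Put $\mu=|\varphi|/\varphi$, so that $E|\varphi|=f_*|\varphi|-{\rm Re}(\mu f_*\varphi)$. Then
$$\int_KE|\varphi|+\int_{\mathbb C\smallsetminus K}E'|\varphi|\ \le\ \int_{K^+\smallsetminus K}|\varphi|+\Big|\int_K\mu\,(f_*\varphi-\varphi)\Big|.$$
The first term on the right is $\lesssim\delta$, since the ring has logarithmic width $\delta$ in the chart. By (9) and 3.2(c), it remains to show that
$$\Big|\int_K\frac{\mu}{z(z-v_1)}\Big|\lesssim1.$$

This needs an argument, since $v_1$ may be very small. The integral of $1/|z(z-v_1)|$ over $|z|\le2|v_1|$ is an absolute constant. So is the integral of $|1/(z(z-v_1))-1/z^2|$ over $|z|\ge2|v_1|$. By (7), the set $K$ lies between two round disks about $0$ with radii $\asymp1$. Thus we need only bound the integral of $\mu/z^2$ over an arbitrary round annulus about $0$.

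If $z_i$ are the roots of $P$, then $\mu$ is a unimodular constant times
$$\frac z{|z|}\prod_i\frac{|z-z_i|}{z-z_i}.$$
On the circle $|z|=r$, replace the $i$-th factor by $|z|/z$ if $|z_i|<r$, and by $-|z_i|/z_i$ otherwise. The error in $\mu$ is at most $2\sum\min(r/|z_i|,|z_i|/r)$. After this replacement, $\mu/z^2$ becomes a multiple of a strictly negative power of $z/|z|$, with mean value zero. Integrating the error with respect to $dr/r$, we obtain the bound $8\pi\deg P\lesssim1$. $\square$

## §4. The Dominant Branch

Lemma 3.3 says that the weights are almost positive, and that outside $K_1$ a single preimage carries almost all of the weight. We now show that the second property spreads inward. Recall that $T=4q^6$.

> **Lemma 4.1.** *There exists $0<\rho\lesssim\sqrt\delta$ with the following property. Every $z\in K_5$ with ${\rm dist}(z,Z\cup V)\ge\rho$ has a preimage $y$ such that*
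> $$|h_y-1|+\sum_{y'\ne y}|h_{y'}|\le1/T.\tag{10}$$
> *If $z\notin K_2$, then $y=g(z)$.*

**Proof.** We first convert 3.3 into pointwise bounds. Let $Y=Z\cup V$. Suppose that $\tau$ is univalent on $\mathbb D_s$, and that $\chi=\tau^2$ is a local isometry from $\mathbb D_s$ into $K_6\smallsetminus Y$. Then at the point $z=\chi(0)$ we have
$$E+|H|\lesssim\delta/s^2,\qquad\text{and}\qquad E'\lesssim\delta/s^2\ \text{ if the image misses }K_1.\tag{11}$$
For $E$ and $E'$ this is the sub-mean-value inequality, since $\chi$ is at most two-to-one. For $H=(f_*\varphi-\varphi)/\varphi$, let $v$ be $0$ or $v_1$. Since $\tau$ omits $\pm\sqrt v$, the quarter theorem gives
$$s^2/|\varphi(z)|=4|z|\,s^2|\tau'(0)|^2\le64\,|z|\,|z-v|.$$
The bound for $H$ now follows from (9) and 3.2(c), since $|z|\lesssim1$.

Now let $z\in K_5$ and ${\rm dist}(z,Y)\ge\rho$, where $0<\rho\le1$ is arbitrary for the moment. Take the local isometry $\chi:\Sigma\to\mathbb C\smallsetminus Y$ of Lemma A.1, with $\chi(0)=z$. Let $x_1\ge0$ be the first time at which the ray $\chi(x)$ is not interior to $K_2$. The rectangle
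$$4\#Y<{\rm Re}\,\zeta<x_1,\qquad|{\rm Im}\,\zeta|<1$$
lies in $\Sigma$, and maps at most two-to-one into $K_3$. By 3.2(a), it follows that $x_1\lesssim1$.

Hence, for $0\le x\le x_1$, there is a disk in $\Sigma$ about $x$ with radius $s(x)\le1$, where $s(x)\asymp\rho+x$. Its image lies in $K_6$, and for $x=x_1$ it misses $K_1$.

Since $\Sigma$ is simply connected, $\chi$ lifts under $f$ to a map $\tilde g:\Sigma\to W$ which agrees with $g\circ\chi$ near $x_1$. Let $\nu(\zeta)$ be the sum of the weights of all preimages of $\chi(\zeta)$ other than $\tilde g(\zeta)$. This function is holomorphic, and $|\nu|-{\rm Re}\,\nu\le E\circ\chi$. By (11) there exists $0<\varepsilon\lesssim\delta$ such that, with $\beta(x)=\varepsilon/(\rho+x)^2$,
$$|\nu(x_1)|\le\beta(x_1),\qquad|\nu|-{\rm Re}\,\nu\le\beta(x)\quad\text{for }|\zeta-x|<s(x)/2.$$

Fix $x$ and put $\beta=\beta(x)$. On this last disk $\nu+\beta$ has positive real part, and
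$$2\big({\rm Im}\sqrt{\nu+\beta}\,\big)^2=|\nu+\beta|-{\rm Re}(\nu+\beta)\le\beta.$$
The derivative of $\sqrt{\nu+\beta}$ at the center is therefore at most $C\sqrt\beta/s(x)$. That is,
$$|\nu'(x)|\le C\sqrt{\beta(x)}\,\sqrt{|\nu(x)|+\beta(x)}\,\big/\,s(x).$$
It follows that the Lipschitz function $\ell(x)=\sqrt{|\nu(x)|+\beta(x)}$ satisfies $|\ell'(x)|\lesssim\sqrt\varepsilon/(\rho+x)^2$ almost everywhere. Integrating from $x_1$ back to $0$, we obtain $|\nu(0)|\lesssim\delta/\rho^2$.

Take $y=\tilde g(0)$. Then
$$|h_y-1|\le|H(z)|+|\nu(0)|,\qquad\sum_{y'\ne y}|h_{y'}|\le E(z)+|\nu(0)|.$$
Thus the left side of (10) is $\lesssim\delta/\rho^2$, with constants independent of $\rho$, and we can take $\rho=(2q)^C\sqrt\delta$. If $z\notin K_2$, then $x_1=0$, so that $y=g(z)$. $\square$

Define the *thickness* of a point to be
$$u(z)=\min\big(1,\ {\rm dist}(z,Z\cap K_1)\big),\qquad u(\infty)=1.$$
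By 3.2, we have $u=1$ outside $K_2$, and $u(z)\le{\rm dist}(z,Z)$ for $z\in K_5$. The singular values play no part in this definition.

> **Lemma 4.2.** *There exists $\rho_1\lesssim\sqrt\delta$ such that $g$ extends to a branch on the open set $\Omega=\{u>\rho_1\}$, with*
> $$u(g(z))\ \ge\ (1-1/T)\,\big(u(z)-\rho_1\big).\tag{12}$$

**Proof.** The preimage in (10) is the only one whose weight has modulus greater than $1/4$, and this modulus is at least $3/4$. Hence it varies holomorphically with $z$. It defines a branch, still called $g$, on the set of interior points of $K_5$ with ${\rm dist}(z,Z\cup V)>\rho$. This branch agrees with the original one outside $K_2$, and satisfies
$$|g^*\varphi/\varphi-1|\le1/T.\tag{13}$$

Let $\rho_1=C_1\rho$, where $C_1$ is a large constant. Suppose that some $v\in V$ lies within distance $\rho$ of $\Omega\cap K_4$, so that ${\rm dist}(v,Z)\ge(C_1-1)\rho$. Apply A.1 at the point $v$, with $Y=Z$. The function $\tau$ is univalent and non-zero on $\mathbb D_{(C_1-1)\rho}$. By Koebe's theorem, $\tau/\tau(0)=1+O(1/C_1)$ on $\mathbb D_{4\rho}$.

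Thus $\chi=\tau^2$ embeds $\mathbb D_{4\rho}$, and by (1) the image contains no other singular value. Our branch is defined on the image of the ring $\rho<|\zeta|<3\rho$. It extends over the inner disk by 1.1(c), and (13) persists by the maximum principle. In this way $g$ is defined throughout $\Omega$, and (13) holds on $\Omega\cap K_4$.

If $z\notin K_3$, then $g(z)\notin K_2$ by (3), and (12) is clear. Suppose that $z\in\Omega\cap K_3$, and set $R=u(z)-\rho_1$. By A.1 there is a local isometry $\chi:\mathbb D_R\to\Omega\cap K_4$ with $\chi(0)=z$. By (13) and 1.1(a), the locally injective map $g\circ\chi$ omits $Z$, and it multiplies lengths by at least $1-1/T$. Hence any path from $g(z)$ of length less than $(1-1/T)R$ lifts to $\mathbb D_R$, and cannot reach $Z$. This proves (12). $\square$

## §5. The Capacity Estimate

Let $\Omega'$ be the component of $\Omega$ which contains $\infty$. Its complement has finitely many components, since each contains a point of $Z$. Using 1.1(c), extend $g$ from $\Omega'$ over every complementary component which contains at most one singular value. The result is an admissible set $U$. Let $X=X_T$ be the associated compact set of §2, and let $k={\rm cap}\,X$.

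> **Lemma 5.1.** *The set $X$ is contained in $K_2$, and $u\lesssim\sqrt\delta$ on $X$.*

**Proof.** Let $\Omega^*$ be the component of $\{u>8T\rho_1\}$ which contains $\widehat{\mathbb C}\smallsetminus K_2$. For $z\in\Omega^*$ and $j\le T$, it follows inductively from (12) that
$$u(g^j(z))\ \ge\ (1-1/T)^ju(z)-j\rho_1\ \ge\ u(z)/4-T\rho_1\ >\ \rho_1.$$
Each $g^j(\Omega^*)$ is connected and contains $\infty$, and so lies in $\Omega'$. Therefore $\Omega^*\subset U_T$.

If $z\in K_2\smallsetminus Z$, then A.1 with $Y=Z$ provides a ray from $z$ to $\infty$ along which $u\ge u(z)/(4\#Z)$. Hence $z\in\Omega^*$ unless $u(z)\le32\,\#Z\,T\rho_1\lesssim\sqrt\delta$. $\square$

> **Lemma 5.2.** $\ k^{Nq}\lesssim\delta$.

**Proof.** Let $M=|P(x_0)|$ be the maximum of $|P|$ on $X$, and let $\mathcal G$ be the Green function of $X$. The Bernstein–Walsh inequality says that
$$|P|\le M\,e^{(Nq-1)\mathcal G}.\tag{14}$$
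By 2.1 and B.1(b), we have $|P|\le2M$ on a Euclidean disk about $x_0$ of some radius $6r\asymp k$, with $r\le k$. By the Schwarz lemma, $|P|\ge M/2$ for $|z-x_0|<r$.

Since $X$ is uniformly perfect, it contains a point $x$ with $|x-x_0|\le r/2$ and $|x|\gtrsim k$. The Euclidean disk about $x$ of radius $\min(r/2,|x|)\gtrsim k$ misses $Z$. On this disk $|z|\le Ck$ by 2.1, so that $|\varphi|\gtrsim M/k$. Thus ${\rm dist}(x,Z)^2\gtrsim Mk$. Comparing this with 5.1, we obtain
$$Mk\lesssim\delta.$$

On the other hand, $|P|\gtrsim1$ on $\partial K_2$. The mean of $\mathcal G$ over this curve, with respect to harmonic measure at $\infty$, is $\log({\rm cap}\,K_2/k)$. Since $({\rm cap}\,K_2)^q=4t_0\lesssim1$, averaging the logarithm of (14) yields $1\lesssim Mk^{1-Nq}$. Therefore $k^{Nq}\lesssim Mk\lesssim\delta$. $\square$

**Proof of 1.2.** Return to the original coordinate, in which $\psi$ has capacity $\kappa$ and $X$ has capacity $k\kappa$. By 2.2 and 5.2,
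$$\log\kappa(q^{-2})\ \le\ \log\kappa-\frac{\log(1/\delta)}{Nq}+\frac{C\log2q}{q}+\frac C{(\log2q)^\alpha}.$$
The third term on the right can be absorbed in the fourth. Taking the infimum over all $\delta$-charts, we obtain (4). $\square$

## §6. Small Cycles and Herman Rings

We will need the following theorem of Pérez-Marco [PM]: *if the series $\sum(\log\log q_{j+1})/q_j$ converges, then every non-linearizable germ with multiplier $e^{2\pi i\theta}$ has other periodic orbits in every neighborhood of its fixed point.*

**Proof of 0.1(b).** By this theorem, we may assume that $(\log q')/q\to\infty$ along some sequence of consecutive denominators $q,q'$. Take such a pair with $q$ large, and a $q^{-2}$-chart $\psi$ of capacity $\kappa\le2\kappa(q^{-2})$. By (2),
$$\lambda^jG^j(w)=w\,\big(1+O(1/q)\big)\qquad\text{for }|w|<1/2,\ j\le q.$$
The function $D(w)=G^q(w)/w-1$ satisfies $|D|<1$ on this disk, with $0<|D(0)|\le2\pi/q'$.

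Suppose that $D$ has no zero in $\mathbb D_{1/2}$, and put $\delta=(q')^{-1/3}$. Harnack's inequality gives $|D|\le2\delta$ on $\mathbb D_{1/4}$. The average $J=\frac1q\sum_{j=0}^{q-1}\lambda^jG^j$ is close to the identity, with $J'(0)=1$. On $\mathbb D_{1/4}$ it satisfies
$$\lambda J(G(w))-J(w)=\big(\lambda^qG^q(w)-w\big)/q=w\cdot O(\delta/q).$$
Hence $w\mapsto\psi(J^{-1}(w/8))$ is a $\delta$-chart of capacity $8\kappa$. Now (4) gives $\log16\ge(\log q')/(3Nq)-C$, which is eventually false.

Thus $D$ has a zero, and $f$ has a periodic orbit in $\psi(\mathbb D_{2/3}\smallsetminus\{0\})$. The function $1/\psi$ is holomorphic and univalent on $\mathbb D_{3/4}$, with derivative $1/\kappa$ at $0$. So this orbit lies in a region $|z|\ge c\kappa$. Since $B(\theta)=\infty$, Corollary 1.3 shows that $\kappa\to\infty$ with $q$. $\square$

**Proof of 0.1(c).** We use the surgery of Shishikura [Sh]. Passing to an iterate, assume that the ring is invariant. Choose an invariant curve $\Gamma$ in it which misses $S$. Near $\Gamma$, a conformal map $\phi$ carries $\Gamma$ to the unit circle and conjugates $f$ to a rotation $R$.

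Since $f$ is not Möbius, at least one side $D'$ of $\Gamma$ fails to be mapped homeomorphically onto itself by $f$. Let $D$ be the other side. Replacing $\phi$ by $1/\phi$ if necessary, extend it from a neighborhood of $\Gamma$ to a quasiconformal homeomorphism from $D$ to $\mathbb D$. Define
$$\tilde f=\phi^{-1}\circ R\circ\phi\ \text{ on }D,\qquad\tilde f=f\ \text{ on }W\smallsetminus D.$$
For a small disk $\Delta$ which misses $S$, the set $\tilde f^{-1}(\Delta)$ consists of those components of $f^{-1}(\Delta)$ which lie in $D'$, together with at most one disk $\phi^{-1}R^{-1}\phi(\Delta)$. Thus $\tilde f$ is a covering map over the complement of $S$.

Pull back the standard conformal structure by $\phi$ on $D$, and then by the iterates of $\tilde f$, keeping the standard structure elsewhere. The result is invariant. Its dilatation is bounded, since $\tilde f$ is holomorphic outside the invariant disk $D$. Straightening it, we obtain a map of finite type, which is not Möbius by the choice of $D'$. This map has a Siegel disk with rotation number $\pm\theta$, so 0.1(a) applies. $\square$

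## §7. Examples

Let $e_n(z)=(1+z/n)^n$, and let $e_\infty(z)=e^z$. It follows from [M, 1.1 and D.1] that every map with two singular values and a fixed point of multiplier $\lambda=e^{2\pi i\theta}$ is conjugate to
$$f(z)=\lambda\,\frac{e_n(z)-1}{1+b\,(e_n(z)-1)}$$
for some $2\le n\le\infty$ and some $b\in\mathbb C$. Let $r$ be the conformal radius of its Siegel disk about the origin.

> **Corollary 7.1.** *If $|b|\le M$, then*
> $$-B(\theta)-C\ \le\ \log r\ \le\ -B(\theta)/2+C,$$
> *where $C$ depends on $M$ but not on $\theta$ or on the degree $n$. If $b=0$, then $|\log r+B(\theta)|$ is bounded by an absolute constant for all $\theta$ with $B(\theta)<\infty$.*

**Proof.** The lower bound follows from 0.3, since these maps are univalent and finite on a common disk. For the upper bound take $a=n(e^{2\pi i/n}-1)$, with limit $2\pi i$ for $n=\infty$, so that $f(a)=0$. In the coordinate $1/z-1/a$, the two singular values are bounded and differ by $1/\lambda$. For the two pairs we can take $\{0,a\}$ and $\{1,a+e^{2\pi i/n}\}$, which remain disjoint in the limit as $n\to\infty$. Thus $c_0$ depends only on $M$, and 1.3 applies with $N\le2$.

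If $b=0$, keep the same pairs but use the coordinate $1/z$. This is allowed, since $\infty$ is either a fixed critical point or an essential singularity. Now $N=1$. $\square$

> **Corollary 7.2.** *For the families $\lambda\sin z$ and $\lambda\tan z$ we have $\log r(\theta)=-B(2\theta)/2+O(1)$. For the family $\lambda z\exp(z^N/N)$ we have $\log r(\theta)=-B(N\theta)/N+O(1)$.*

**Proof.** The substitution $\zeta=z^2$, or $\zeta=z^N$, semiconjugates these maps to
$$\lambda^2\sin^2\!\sqrt\zeta,\qquad\lambda^2\tan^2\!\sqrt\zeta,\qquad\lambda^N\zeta e^\zeta,$$
and raises the conformal radius to the corresponding power. Each of these functions has just one singular value in $\mathbb C\smallsetminus\{0\}$, so 0.2 applies. $\square$

**Remark 7.3.** The function $z\exp(z^N/N)$ has exactly $N$ singular values in $\mathbb C\smallsetminus\{0\}$. Let $N\theta$ have continued fraction $[0;m,1,1,\ldots]$. Then $B(N\theta)=\log m+O(1)$, while $B(\theta)\ge\log m$. Thus $\log r(\theta)\ge-B(\theta)/N-C$ along a sequence with $B(\theta)\to\infty$, and the factor $1/N$ in 0.2 is best possible.

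## Appendix A. Flat Geometry

Let $P$ be a non-zero polynomial, and give $\mathbb C$ the metric $|P(z)/z|^{1/2}|dz|$. Let $Y$ be a finite set which contains the origin and the zeros of $P$.

> **Lemma A.1.** *Suppose that $s={\rm dist}(z,Y)>0$. There exist a simply connected domain $\Sigma\supset\mathbb D_s$ and a univalent function $\tau$ on $\Sigma$ so that $\chi=\tau^2$ is a local isometry from the Euclidean metric on $\Sigma$ into $\mathbb C\smallsetminus Y$, with $\chi(0)=z$. Furthermore, for every $x\ge0$, the domain $\Sigma$ contains the disk of radius $(s+x)/(4\#Y)$ about $x$. In particular,*
> $${\rm dist}(\chi(x),Y)\ge(s+x)/(4\#Y).$$

**Proof.** The substitution $z=\tau^2$ turns $P(z)\,dz^2/z$ into $4P(\tau^2)\,d\tau^2$. This differential is holomorphic on the plane, and its metric is complete. Starting from a square root of the given point, follow each straight ray until it meets a square root of a point of $Y$, or forever if it meets none.

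By Teichmüller's uniqueness theorem [St, §14], for a holomorphic quadratic differential on a simply connected domain, two points are joined by at most one geodesic, and there are no geodesic loops. So these rays are embedded and disjoint, and at most $2\#Y$ of them are stopped. The exponential map $\tau$ is therefore univalent on a domain $\Sigma$ obtained from $\mathbb C$ by removing at most $2\#Y$ radial half-lines, all outside $\mathbb D_s$.

Rotate so that the positive real axis makes an angle of at least $\pi/(2\#Y)$ with each half-line. The Euclidean distance from $x$ to $\partial\Sigma$ is then at least $\max(s-x,\ x/\#Y)$, which is at least $(s+x)/(4\#Y)$. The last statement follows by lifting paths. $\square$

## Appendix B. Uniformly Perfect Sets

In this appendix distances are Euclidean. A compact set $X\subset\mathbb C$ of diameter $d>0$ is *uniformly perfect* with constant $c$ if it meets every annulus $cr\le|z-x|\le r$ with $x\in X$ and $0<r\le d$. Pommerenke [Po] proved that, for all such $x$ and $r$,
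$${\rm cap}\big(X\cap\{|z-x|\le r\}\big)\ge c'r,$$
where $c'>0$ depends only on $c$. We record three standard consequences. Assume that $\widehat{\mathbb C}\smallsetminus X$ is connected, and let $\mathcal G$ be its Green function with pole at $\infty$, extended by zero on $X$.

> **Lemma B.1.** *There exist $C,\alpha>0$, depending only on $c$, so that:*
>
> (a) *$d/C\le{\rm cap}\,X\le d$;*
>
> (b) *$\mathcal G(z)\le C\,(|z-x|/d)^{2\alpha}$ for every $x\in X$;*
>
> (c) *the hyperbolic distance from $z$ to $\infty$ in $\widehat{\mathbb C}\smallsetminus X$ is at most $C\big(1+\mathcal G(z)^{-1/\alpha}\big)$.*

**Proof.** Statement (a) is the case $r=d$ of Pommerenke's theorem. Normalize so that $d=1$. The Green function of $X\cap\{|z-x|\le r\}$ is at most $\log(2/c')$ for $|z-x|\le r$, and at least $\log R$ for $|z-x|=Rr$. Take $R=(2/c')^2$. The maximum principle gives
$$\max_{|z-x|\le r}\mathcal G\ \le\ \tfrac12\max_{|z-x|\le Rr}\mathcal G.$$
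Since $\mathcal G(z)\le\log(1+|z-x|)+C$ by (a), iteration yields (b).

For (c), let $t=\min(1,\mathcal G(z))$. The set $\{\mathcal G>t/2\}$ is connected. By (b), the point $z$ can therefore be joined to $\infty$ by a path which keeps a distance $\epsilon=t^{1/(2\alpha)}/C$ from $X$. Follow this path until it reaches distance $2$ from $X$. In a grid of mesh $\epsilon/10$, this part of the path meets at most $C/\epsilon^2$ squares, each of bounded hyperbolic diameter. The remaining distance to $\infty$ is bounded. $\square$
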